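# On the weighted fundamental lemma for Lie algebras in arbitrary characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the weighted fundamental lemma for the Lie algebra of an unramified group over every non-archimedean local field, with no condition on the residue characteristic. We deduce the identity of Chaudouard and Laumon between orbital integrals truncated by a divisor, for all regular semisimple elements and under an explicit and optimal condition on the divisor. The proof starts from the lemma in large characteristic, which enters through Arthur's stabilization of invariant weighted orbital integrals.

## 1. Introduction

**1.1.** The stabilization of the trace formula rests on identities, conjectured by Arthur [A3, Conjecture 5.1], between weighted orbital integrals on an unramified group and on its endoscopic groups. This article concerns their Lie algebra form.

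Chaudouard and Laumon [CL1] obtained a version of these identities from the homology of truncated affine Springer fibres. They work over a local function field and make four assumptions: the characteristic is large, the element lies in an unramified torus, it is equivalued, and the truncation parameter is sufficiently regular.

Later progress came from the Hitchin fibration. Ngô [N] proved the unweighted lemma, and Chaudouard and Laumon [CL2] proved the weighted lemma for split data. Halleck-Dubé [HD] recently treated all unramified groups, and Gratien and Pigé [GP] gave another proof of the underlying global identities. All these works assume that the residue characteristic $p$ is large with respect to the group. So does the passage to characteristic zero [W2].

For the unweighted lemma on *groups*, the restriction on $p$ was removed by Hales [H] in characteristic zero and by Bartling and Ito [BI] in positive characteristic. For small $p$, however, no exponential map is available to pass from the unit function of the group to that of the Lie algebra.

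**1.2.** Let $F$ be a non-archimedean local field, with ring of integers $\mathcal O$ and Galois group $\Gamma$. Let $G$ be a reductive group over $\mathcal O$, $M$ a Levi subgroup, and $M'$ an unramified elliptic endoscopic datum for $M$. Write $r_M^G(X)$ for the weighted orbital integral of $\mathbf 1_{\mathfrak g(\mathcal O)}$, normalized by the Weyl discriminant. The weighted fundamental lemma is the identity

$$\sum_X\Delta(Y,X)\,r_M^G(X)=\sum_{G'\in\mathcal E_{M'}(G)}\iota_{M'}(G,G')\,s_{M'}^{G'}(Y).\tag{1.1}$$

The notation is Arthur's and is recalled in §3.2. The case $M'=M$ defines the functions $s_M^G$ inductively.

**Theorem 1.1.** — *The identity (1.1) holds for every $F$, of any characteristic and any residue characteristic, and for every $G$-regular semisimple $Y\in\mathfrak m'(F)$.*

Now let $T$ be any maximal $F$-torus of $M$, let $\gamma\in\mathfrak t(F)$ be $G$-regular, and let $\kappa\in\hat T^\Gamma$. Let $\hat G_1,\dots,\hat G_n$ be the maximal groups among the connected centralizers in $\hat G$ of elements of $\kappa Z_{\hat M}$. Each non-empty $\Gamma$-stable set $I$ of indices gives a quasi-split group $G_I$, dual to $(\bigcap_{i\in I}\hat G_i)^0$.

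A truncation divisor $D$ is the same thing as an orthogonal family $(D_P)$, indexed by the parabolic subgroups with Levi factor $M$. It defines a weight that counts lattice points, and hence integrals $J_D(G,\kappa)$ and stable integrals $J_D(G_I,1)$. We include the transfer factor and the discriminant in these integrals (§8.1). Finally, $\gamma$ defines an orthogonal family $D_\gamma$, whose value at $P$ is the projection of $\frac12\sum_{\alpha\in\Phi^{N_P}}\operatorname{val}(\alpha(\gamma))\,\alpha^\vee$.

**Theorem 1.2.** — *If $D$ is $\Gamma$-stable and the family $D-D_\gamma$ is positive, then*
$$J_D(G,\kappa)=\sum_{I}(-1)^{|I/\Gamma|-1}J_D(G_I,1).$$
*The condition on $D$ is optimal: the identity can fail when all edges of $D-D_\gamma$ have lattice length $-1$.*

This is the main theorem of [CL1], with the first three assumptions removed and the fourth made explicit. Our results are identities between integrals. They do not address the purity conjectures or the homological exact sequence of [CL1].

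**1.3.** In characteristic zero we argue by induction on the number of roots. If some root takes a unit value on $\gamma$, the identity descends to a smaller group. When $\gamma$ is elliptic in $M$ and $M\ne G$, we show that the difference between the two sides of (1.1) is unchanged when $\gamma$ is translated by an integral element of the split centre of $\mathfrak m$. A suitable translation then brings us back to the first case.

The invariance comes from Arthur's local theorem [A3, A4], applied to small congruence subgroups. That theorem holds over every $p$-adic field, given the weighted lemma at almost all places of number fields. Through it our results depend on [N], [HD] and [W2], and they do not give a new proof in large characteristic.

Several other ideas are borrowed. The induction starts with the case $M=G$, which we derive from Waldspurger's theorem on Fourier transforms. That such a derivation is possible was found by Kazhdan and Varshavsky [KV]; see also [BP]. Ferrari [F] related the Lie algebra lemma to congruence subgroups. The passage to positive characteristic uses a henselian ring of close fields, following Li-Huerta and Bartling–Ito [BI]. Lattice-point weights are compared with Arthur's weights as in the first part of [CL2].

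**1.4.** Sections 2 and 3 fix notation and restate (1.1) in terms of root systems. Section 4 contains the descent formulas. Sections 5 and 6 prove Theorem 1.1 in characteristic zero, and Section 7 in positive characteristic. Section 8 proves Theorem 1.2.

## 2. Notation

**2.1.** Let $\varpi$ be a uniformizer of $F$, $\mathbb F_q$ the residue field, $\bar F$ a separable closure with integers $\bar{\mathcal O}$, and $\Gamma_0\subset\Gamma$ the inertia group. We normalize $\operatorname{val}(\varpi)=1$ and $|\varpi|=q^{-1}$.

Fix an $F$-torus $T$ and a $\Gamma$-stable reduced root datum $(X^*(T),\Phi,X_*(T),\Phi^\vee)$. Call $\Phi$ *unramified* if $\Gamma_0$ acts on $X^*(T)$ through the Weyl group $W(\Phi)$. The datum then determines a pinned reductive $\mathcal O$-group $G=G_\Phi$, with Borel subgroup $B_0=T_0N_0$. Let $X_-\in\mathfrak g(\mathcal O)$ be the sum of the negative simple root vectors given by the pinning.

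Let $\mathcal X_\Phi$ be the $F$-variety of admissible embeddings $j:T\to G$. It is a form of $G/T_0$. Let $G_{\rm sc}$ be the simply connected cover of the derived group, and $T_{\rm sc}$ the torus with cocharacter group $\mathbb Z\Phi^\vee$.

A *subsystem* is a $\Gamma$-stable subset $\Psi\subset\Phi$ that is stable under its own reflections. All our constructions apply to $(T,\Psi)$. A subsystem of a ramified system is ramified. For a character $\kappa:\mathbb Z\Phi^\vee\to\mathbb C^\times$ and a linear form $\xi$ on $\mathbb R\Phi^\vee$, put
$$\Psi_\kappa=\{\alpha\in\Psi:\kappa(\alpha^\vee)=1\},\qquad \Psi^\xi=\{\alpha\in\Psi:\xi(\alpha^\vee)=0\}.$$
The stabilizer of $\xi$ in $W(\Psi)$ is $W(\Psi^\xi)$. Hence, for $\Gamma$-invariant $\xi$, the system $\Psi$ is unramified if and only if $\Psi^\xi$ is.

**2.2.** Fix a *regular* element $\gamma\in\mathfrak t(F)$, meaning that $\alpha(\gamma)\neq0$ for all roots. Call it *integral* if it lies in $X_*(T)\otimes\bar{\mathcal O}$. In the rest of this section $\Phi$ is unramified. Put
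$$\Omega_\Phi=\{j\in\mathcal X_\Phi(F):j(\gamma)\in\mathfrak g(\mathcal O)\}.$$

Let $E/F$ be a finite Galois extension splitting $T$, and identify $T$ with $T_0$ over $E$. Every $j$ has the form $t\mapsto x^{-1}tx$ with $x\in T(E)\backslash G(E)$. We may take $x=uk$ with $u\in N_0(E)$ and $k\in G(\mathcal O_E)$. Since $\gamma$ is regular,

$$u\mapsto\operatorname{Ad}(u^{-1})\gamma-\gamma\quad\text{is an isomorphism }N_0\to\mathfrak n_0.\tag{2.1}$$

It follows that $\Omega_\Phi$ is compact and open, and that it is empty unless $\gamma$ is integral.

**2.3. Base points.** The following form of Kostant's section exists in every characteristic.

**Lemma 2.1.** — *The closed subscheme of $\mathcal X_\Phi$ defined by $j(\gamma)\in X_-+\mathfrak b_0$ is a trivial $N_0$-torsor. The same holds for a family $(T,\gamma)$ over an affine base on which all the $\alpha(\gamma)$ are invertible.*

*Proof.* — Work étale locally, so that $T=T_0$ and $j(\gamma)=\operatorname{Ad}(g)\gamma$. Suppose a geometric point $g\in N_0wB_0^-$ satisfies the condition. Then $\operatorname{Ad}(w)\mathfrak b_0^-$ meets $X_-+\mathfrak b_0$. It therefore contains all negative simple root spaces, so $w=1$.

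The subscheme thus lies in the open cell, where $g=n\bar n$ with $n\in N_0$ and $\bar n\in N_0^-$. There the condition reads $\operatorname{Ad}(\bar n)\gamma=\gamma+X_-$, which has exactly one solution by (2.1) for $N_0^-$. So we have an $N_0$-torsor. It is trivial because the base is affine and $N_0$ is filtered by vector groups. ∎

We call a rational point of this subscheme a *Kostant point*, and we fix one, $j_0$.

From now on $\kappa$ is a $\Gamma$-invariant character of $\mathbb Z\Phi^\vee$. Let $\mathbf e:\mathbb C\to\mathbb C^\times$ be the exponential with kernel $\mathbb Z$. The lattice $\{(\lambda,c)\in\mathbb Z\Phi^\vee\times\mathbb C:\kappa(\lambda)=\mathbf e(c)\}$ is the cocharacter group of an extension

$$1\to\mathbb G_m\to T_\kappa\to T_{\rm sc}\to1.\tag{2.2}$$

For $j\in\mathcal X_\Phi(F)$, the transporter from $j_0$ to $j$ in $G_{\rm sc}$ is a $T_{\rm sc}$-torsor. Its boundary lies in $\operatorname{Br}(F)=\mathbb Q/\mathbb Z$, and we write $\langle\kappa,j\rangle$ for the image of that class under $\mathbf e$. This is the Tate–Nakayama pairing. It is independent of $j_0$ and invariant under $G_{\rm sc}(F)$.

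In characteristic zero, Kottwitz's theorem [K2] says that $\langle\kappa,j\rangle$ is the Langlands–Shelstad transfer factor, without its discriminant term. Conventions may replace $\kappa$ by $\kappa^{-1}$, which changes none of the endoscopic groups.

**2.4. Measures.** A generator over $\mathcal O_E$ of the invariant volume forms on $G/T_0$ defines a measure $|\omega|$ on $\mathcal X_\Phi(F)$. Put
$$|\gamma|_\Phi=\prod_{\alpha\in\Phi}|\alpha(\gamma)|^{1/2},\qquad dj=|\gamma|_\Phi\,\frac{q^{\dim G}}{|G(\mathbb F_q)|}\,|\omega|.$$
On each $G(F)$-orbit, $dj=|\gamma|_\Phi\,dg/dt$. Here $G(\mathcal O)$ has volume $1$, and $dt$ is defined by $\bigwedge d\chi_i/\chi_i$ for a basis $(\chi_i)$ of $X^*(T)$. In particular $dt$ does not depend on $\Phi$. The measure $dj$ is unchanged by central isogenies.

**2.5. Polytopes.** Let $j$ correspond to $x$ as in §2.2. For a positive system $B\subset\Phi$, write $x\in N_B(E)\,t\,G(\mathcal O_E)$ with $t\in T(E)$. Define $H_B(j)\in X_*(T)\otimes\mathbb R$ by $\chi(H_B(j))=\operatorname{val}\chi(t)$. Up to a common translation, these points depend only on $j$. The next lemma is the rank one computation underlying [GKM].

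**Lemma 2.2.** — *If $B$ and $B'$ are adjacent and separated by $\alpha\in B$, then $H_B(j)-H_{B'}(j)=m\alpha^\vee$ with $m\ge0$. If $j\in\Omega_\Phi$, then $m\le\operatorname{val}\alpha(\gamma)$.*

*Proof.* — Write $x=x_\alpha(c)uk$, with $u$ in the unipotent radical of the parabolic subgroup generated by $B$ and $B'$. A calculation in $\mathrm{SL}_2$ gives $m=\max(0,-\operatorname{val}c)$. If $j\in\Omega_\Phi$, then $c\,\alpha(\gamma)\in\mathcal O_E$. ∎

Let $\Pi(j)$ be the convex hull of the $H_B(j)$, viewed up to translation as a polytope in $\mathbb R\Phi^\vee$. It is invariant under $G_{\rm ad}(\mathcal O)$. Let $\Pi(j)^\xi$ be the face on which a linear form $\xi$ is maximal. It is the hull of the $H_B(j)$ such that $\xi$ is dominant for $B$.

## 3. Weighted orbital integrals

**3.1.** Let $v$ be a translation-invariant function on polytopes. For an unramified subsystem $\Psi$, put
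$$J(\Psi,\kappa,v)=\int_{\Omega_\Psi}\langle\kappa,j\rangle\,v(\Pi(j))\,dj .$$
For a ramified subsystem, put $J(\Psi,\kappa,v)=0$.

Let $\pi:\mathbb Z\Phi^\vee\to\mathbb Z^d$ be a $\Gamma$-invariant homomorphism. Let $v_\pi(\Pi)$ be the volume of $\pi(\Pi)$ in $\mathbb R^d$, so that $v_\pi=1$ when $d=0$. Write $J_\pi(\Psi,\kappa)=J(\Psi,\kappa,v_\pi)$.

Through $\pi$, each $z\in(\mathbb C^\times)^d$ defines a character of $\mathbb Z\Phi^\vee$. This character has a $\Gamma$-invariant logarithm, so $\langle\kappa z,j\rangle=\langle\kappa,j\rangle$.

Call $\Psi$ *full* if $\pi(\mathbb Z\Psi^\vee)$ has finite index $c(\Psi)$ in $\mathbb Z^d$. If $\Psi$ is not full, then $J_\pi(\Psi,\kappa)=0$. The system $\Psi_{\kappa z}$ is full for only finitely many $z$. When $\Psi$ is full, $\Psi_z=\Psi$ for exactly $c(\Psi)$ values of $z$. There is therefore a unique function $S_\pi$ on subsystems that vanishes on those which are not full and satisfies

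$$J_\pi(\Psi,1)=\sum_{z\in(\mathbb C^\times)^d}S_\pi(\Psi_z)\quad\text{for all }\Psi.\tag{3.1}$$

**Theorem 3.1.** — *For all $F$, $T$, $\Phi$, $\gamma$, $\kappa$ and $\pi$ as above,*
$$J_\pi(\Phi,\kappa)=\sum_{z\in(\mathbb C^\times)^d}S_\pi(\Phi_{\kappa z}).\tag{W}$$

The proof occupies the rest of this section and Sections 4 to 7. Both sides vanish unless $\Phi$ is full and unramified, which we assume. Composing $\pi$ with an injection $\mathbb Z^d\to\mathbb Z^d$ of index $m$ leaves $S_\pi$ unchanged and multiplies both sides by $m$.

**3.2. Comparison with (1.1).** Let $M'$ be given by $s\in Z_{\hat M'}^\Gamma$. The set $\mathcal E_{M'}(G)$ consists of the elliptic data $G'$ defined by the elements of $sZ_{\hat M}^\Gamma/Z_{\hat G}^\Gamma$, and
$$\iota_{M'}(G,G')=|Z_{\hat M'}^\Gamma/Z_{\hat M}^\Gamma|\;|Z_{\hat G'}^\Gamma/Z_{\hat G}^\Gamma|^{-1}.$$

Take $\gamma=Y$, take for $T$ its connected centralizer in $M'$, and take for $\kappa$ the restriction of $s$. Let $\pi$ be the projection onto the coinvariants of the permutation module $\mathbb Z\Phi^\vee/\mathbb Z\Phi_M^\vee$. Then $(\mathbb C^\times)^d=Z_{\hat M}^\Gamma/Z_{\hat G}^\Gamma$, the function $v_\pi$ is Arthur's weight, and $J_\pi(\Phi,\kappa)$ is the left side of (1.1).

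In positive characteristic this fixes our reading of (1.1). The transfer factor is normalized by the Kostant point, as in [N], and the sum runs over classes of embeddings of $T$. These are the same as classes of elements when $\gamma$ has trivial stabilizer in $W(\Phi)$.

The datum $G'$ defined by $sz$ has root system $\Psi=\Phi_{\kappa z}$, and it is elliptic exactly when $\Psi$ is full. In that case the surjection $Z_{\hat G'}^\Gamma/Z_{\hat G}^\Gamma\to Z_{\hat M'}^\Gamma/Z_{\hat M}^\Gamma$ has kernel of order $c(\Psi)$, so $\iota_{M'}(G,G')=c(\Psi)^{-1}$. The same calculation inside $G'$, together with (3.1), gives $s_{M'}^{G'}(Y)=c(\Psi)S_\pi(\Psi)$. Thus (1.1) is (W) for this choice of $\pi$.

**3.3. Enlarging the centre.** Embed the centre $Z$ of $G$ in an unramified induced torus $R$. Replace $G$ by $(G\times R)/Z$ and $T$ by $(T\times R)/Z$. For each unramified subsystem, this leaves $\Omega_\Psi$, $\langle\kappa,j\rangle$ and $\Pi(j)$ unchanged. It multiplies $dj$ by a constant independent of $\Psi$. In proving (W) we may therefore assume:

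**(Z)** *The centre $Z$ of $G$ is an induced torus.*

Under (Z), every root is primitive in $X^*(T)$, and the map $X_*(T)^\Gamma\to X_*(T/Z)^\Gamma$ is surjective.

**3.4.** The next lemma follows Kottwitz [K1, §7].

**Lemma 3.2.** — *The systems $\Phi_{\kappa z}$ are either all ramified or all unramified. If they are ramified and $F$ has characteristic zero, both sides of (W) vanish.*

*Proof.* — Let $\xi$ be a generic linear form factoring through $\pi$. The system $(\Phi_{\kappa z})^\xi$ is independent of $z$. By §2.1 this proves the first assertion, and the right side of (W) vanishes in the ramified case.

Let $\tilde G\supset G_{\rm sc}$ be an enlargement as in §3.3, with maximal torus $\tilde T$ and quotient torus $C$. An element $g\in\tilde G(\mathcal O)$ preserves $\Omega_\Phi$, $dj$ and $\Pi(j)$. It multiplies $\langle\kappa,j\rangle$ by $\chi(g)$, where $\chi$ is the character of $C(F)$ obtained from $\kappa$ and the boundary map $C(F)\to H^1(F,T_{\rm sc})$.

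Choose an extension $\tilde\kappa$ of $\kappa$ to $X_*(\tilde T)$. Up to inversion, the Langlands parameter of $\chi$ is $\sigma\mapsto\sigma(\tilde\kappa)\tilde\kappa^{-1}$. If $J_\pi(\Phi,\kappa)\ne0$, then $\chi$ is trivial on $C(\mathcal O)$, so $\Gamma_0$ fixes $\tilde\kappa$. The dual of $\tilde G$ has simply connected derived group, so the stabilizer of $\tilde\kappa$ in $W(\Phi)$ is $W(\Phi_\kappa)$. Hence $\Phi_\kappa$ is unramified. ∎

**Lemma 3.3.** — *Let $\Theta_1,\dots,\Theta_m$ be subsystems such that $J_\pi(\Psi,1)=\sum_iJ_\pi(\Psi\cap\Theta_i,1)$ for all $\Psi$. Then $S_\pi(\Psi)=\sum_iS_\pi(\Psi\cap\Theta_i)$ for all $\Psi$.*

*Proof.* — The right side has the two properties that characterize $S_\pi$. ∎

## 4. Descent

**4.1.** We begin with parabolic descent.

**Lemma 4.1.** — *Let $\xi$ be $\Gamma$-invariant, and put $v^\xi(\Pi)=v(\Pi^\xi)$. Then $J(\Psi,\kappa,v^\xi)=J(\Psi^\xi,\kappa,v)$.*

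*Proof.* — We may assume that $\Psi=\Phi$ is unramified. For each $j$, the form $\xi$ defines a parabolic $F$-subgroup containing $j(T)$. It is conjugate under $G_{\rm sc}(\mathcal O)$ to a fixed standard parabolic $LU$, where $L=G_{\Phi^\xi}$. So $j=\operatorname{Ad}(ku)j'$ with $k\in G_{\rm sc}(\mathcal O)$, $u\in U(F)$ and $j'\in\mathcal X_{\Phi^\xi}(F)$. By §2.5 we have $\Pi(j)^\xi=\Pi(j')$.

If $j'$ is a Kostant point for $L$, the analogue of (2.1) for the opposite radical shows that a $U^-(F)$-conjugate of $j'$ is a Kostant point for $G$. Hence $\langle\kappa,j\rangle=\langle\kappa,j'\rangle$ for every $j'$.

Finally, the set of $u$ such that $j\in\Omega_\Phi$ is empty unless $j'\in\Omega_{\Phi^\xi}$. In that case it has volume $|\gamma|_{\Phi^\xi}/|\gamma|_\Phi$. The formula $dg=dk\,du\,dl$ finishes the proof. ∎

Let $\mathfrak a$ be the space of $\Gamma$-coinvariants of $\mathbb R\Phi^\vee$. Since $\Phi$ is full, $d\le\dim\mathfrak a$.

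**Corollary 4.2.** — *If $d<\dim\mathfrak a$, then (W) for $\Phi$ follows from (W) for its proper subsystems.*

*Proof.* — The coroots define a hyperplane arrangement in $\mathfrak a^*$. A generic translate of $\pi^*(\mathbb R^d)^*$ meets its cones of codimension $d$ in finitely many points $\xi_i$, all non-zero. Maximizing a generic linear form along the fibres of $\mathfrak a\to\mathbb R^d$ shows that the sets $\pi(\Pi(j)^{\xi_i})$ tile $\pi(\Pi(j))$. This is Arthur's descent formula [A2, Proposition 7.1], and it holds for the polytopes of every subsystem.

Lemma 4.1 now gives $J_\pi(\Psi,\kappa)=\sum_iJ_\pi(\Psi\cap\Phi^{\xi_i},\kappa)$ for all $\Psi$ and $\kappa$. Apply Lemma 3.3. ∎

**4.2.** Suppose that $\gamma$ is integral, and put $\Psi^\gamma=\{\alpha\in\Psi:\operatorname{val}\alpha(\gamma)>0\}$. This is a closed subsystem of $\Psi$. For bad $p$ it need not be a Levi subsystem.

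If $\Phi^\gamma$ is unramified, we realize $G_1=G_{\Phi^\gamma}$ inside $G$ as follows. Let $\sigma\in\Gamma$ lift Frobenius. By Lang's theorem, $G$ has a maximal $\mathcal O$-torus whose character group is $X^*(T)$, with Frobenius acting as $\sigma$. Let $G_1$ be the reductive subgroup containing this torus and having roots $\Phi^\gamma$.

The variety $\mathcal X_{\Phi^\gamma}$ is then a fibre of a $G$-equivariant map $\mathcal X_\Phi\to G/G_1$. Let $j_1\in\mathcal X_{\Phi^\gamma}(F)$ be a Kostant point for $G_1$. Put $\eta=\langle\kappa,j_1\rangle$, the pairing being computed in $G$.

**Lemma 4.3.** — *If $\Phi^\gamma$ is ramified, then $\Omega_\Phi$ is empty. Otherwise $J(\Phi,\kappa,v)=\eta\,J(\Phi^\gamma,\kappa,v)$.*

*Proof.* — Take $E$ large. Let $G_2\subset G_{\mathcal O_E}$ be the reductive subgroup containing $T_0$ with roots $\Phi^\gamma$, and put $N_2=N_0\cap G_2$. Let $j\in\Omega_\Phi$ correspond to $x=uk$. We claim that $u\in N_2(E)N_0(\mathcal O_E)$.

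We argue by induction on the height $h$. Suppose that
$$u\in N_2(E)\,u'u''N_0(\mathcal O_E),$$
where $u'=\prod x_\alpha(c_\alpha)$ runs over the roots of height $h$ outside $\Phi^\gamma$, and $u''$ involves only roots of greater height. For $n\in N_2(E)$ and such a root $\alpha$, the $\alpha$-component of $\operatorname{Ad}(nu'u'')^{-1}\gamma$ is $\pm c_\alpha\alpha(\gamma)$. As $\alpha(\gamma)$ is a unit, $c_\alpha$ is integral. We may therefore move $u'$ to the right and pass to height $h+1$. This proves the claim, so $x\in G_2(E)G(\mathcal O_E)$.

Consider the $F$-subgroup of $G$ containing $j(T)$ and having roots $\Phi^\gamma$. Schematic closure commutes with flat base change. So the closure of this subgroup in $G$ becomes, over $\mathcal O_E$, a $G(\mathcal O_E)$-conjugate of $G_2$. The closure is thus a reductive $\mathcal O$-group, and $\Phi^\gamma$ is unramified.

The claim also shows that the image of $j$ in $(G/G_1)(F)$ is an $\mathcal O_E$-point, hence an $\mathcal O$-point. By Lang's theorem, $G_{\rm sc}(\mathcal O)$ acts transitively on $(G/G_1)(\mathcal O)$. So $\Omega_\Phi$ fibres over this set with fibre $\Omega_{\Phi^\gamma}$. The volume of the base cancels the ratio of the constants in §2.4, and $|\gamma|_\Phi=|\gamma|_{\Phi^\gamma}$.

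An Iwasawa decomposition in $G_1$ is also one in $G$, so the polytopes agree. The two pairings differ by the factor $\eta$. ∎

Apply this lemma to every subsystem, with $\kappa=1$. Lemma 3.3 then gives

$$S_\pi(\Psi)=S_\pi(\Psi^\gamma).\tag{4.1}$$

**4.3.** It remains to control $\eta$, even when $T$ is wildly ramified. We use purity for the Brauer group [C]: on a regular integral noetherian scheme, a Brauer class of the function field extends to the scheme if it extends at every point of codimension one.

**Lemma 4.4.** — *Assume that $F$ has characteristic zero and that (Z) holds. Let $\Psi=\Phi^\gamma\cap\Phi_{\kappa_1}\cap\dots\cap\Phi_{\kappa_r}$, where the $\kappa_i$ are $\Gamma$-invariant and $\kappa_1=\kappa$. If $\Psi$ is unramified and $\Omega_\Psi\neq\emptyset$, then $\eta=1$.*

*Proof.* — Put $H=G_\Psi$. In this proof the subset $\Phi^\gamma$ is held fixed while the element varies.

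The polynomial $\prod_{\alpha\in\Phi\setminus\Phi^\gamma}\alpha$ extends to an invariant polynomial on $\mathfrak h_F$. Every point of $\mathfrak h(\bar{\mathcal O})$ lies in a Borel subalgebra over $\bar{\mathcal O}$. The polynomial therefore takes integral values on $\mathfrak h(\bar{\mathcal O})$, and so it has integral coefficients. Let $\mathfrak h^\circ$ be the open $\mathcal O$-subscheme on which it is invertible. For $i\in\Omega_\Psi$, the element $Y_0=i(\gamma)$ belongs to $\mathfrak h^\circ(\mathcal O)$.

Every maximal torus of $H$ inherits $\Phi$, $\Phi^\gamma$ and $\kappa$, because these are invariant under $W(\Psi)$ and $\Gamma$. Let $\mathfrak h^\bullet$ be the affine scheme of pairs $(T',Y)$, where $T'$ is a maximal torus, $Y\in\mathfrak t'$, and $\alpha(Y)$ is invertible for all $\alpha\in\Phi$. The map $\mathfrak h^\bullet\to\mathfrak h^\circ$ is étale and injective on geometric points, so it is an open immersion. Its image meets the special fibre, since the roots are primitive.

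Over $\mathfrak h^\bullet$, Lemma 2.1 gives Kostant points for $G$ and for $G_1$. Their transporter in $G_{\rm sc}$ and the extension (2.2) define a class $\beta\in\operatorname{Br}(\mathfrak h^\bullet)$, and $\eta=\mathbf e(\beta(Y_0))$.

We claim that $\beta$ extends to the generic fibre $\mathfrak h^\circ_F$. For $Y$ in this fibre, let $X_0\in\mathfrak g$ and $X_1\in\mathfrak g_1$ be the corresponding points of the usual Kostant sections. The operator $\operatorname{ad}X_1$ is invertible on $\mathfrak g/\mathfrak g_1$. Hence $X_1$ is regular in $\mathfrak g$, and its centralizer in $G_{\rm sc}$ lies in the inverse image $G_1'$ of $G_1$. The transporter from $X_0$ to $X_1$ is thus a torsor, over all of $\mathfrak h_F^\circ$, under the regular centralizer of $G_1'$.

Let $H'$ be the group with torus $T_{\rm sc}$ and roots $\Psi$. It is obtained from $G_1'$ by iterated endoscopy. By [N, Proposition 2.5.1], the regular centralizer of a group maps to that of an endoscopic group, and this map is the natural isomorphism on the regular semisimple locus. We can therefore push our torsor forward to the regular centralizer $\mathcal J_{H'}$.

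The torus $T_\kappa$, with coroots $(\alpha^\vee,0)$ for $\alpha\in\Psi$, defines a central extension of $H'$ by $\mathbb G_m$. This gives an extension of $\mathcal J_{H'}$ by $\mathbb G_m$ that prolongs (2.2). The boundary of our torsor under this extension prolongs $\beta$, which proves the claim.

Every point of codimension one of $\mathfrak h^\circ$ lies in $\mathfrak h^\bullet$ or in $\mathfrak h_F^\circ$. So $\beta$ extends to $\mathfrak h^\circ$, and $\beta(Y_0)\in\operatorname{Br}(\mathcal O)=0$. ∎

**Proposition 4.5.** — *Assume that $F$ has characteristic zero, that (Z) holds, and that (W) holds for proper subsystems. If $\gamma$ is not integral, or if $\Phi^\gamma\ne\Phi$, then (W) holds.*

*Proof.* — If $\gamma$ is not integral, both sides vanish. By Lemma 4.3 and (4.1), they also vanish if $\Phi^\gamma$ is ramified.

In the remaining case put $\Sigma=\sum_zS_\pi((\Phi^\gamma)_{\kappa z})$. By (4.1) the right side of (W) is $\Sigma$. By Lemma 4.3 and (W) for $\Phi^\gamma$, the left side is $\eta\Sigma$.

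Suppose $\Sigma\neq0$. Unwinding (3.1) produces a system $\Psi=\Phi^\gamma\cap\Phi_{\kappa z}\cap\Phi_{z_2}\cap\dots\cap\Phi_{z_r}$ with $J_\pi(\Psi,1)\ne0$. Replacing $\kappa$ by $\kappa z$ does not change $\eta$, so Lemma 4.4 gives $\eta=1$. ∎

## 5. Fourier transforms and unweighted integrals

**5.1.** In this paragraph $G$ is a reductive group over $\mathbb F_q$ with $2\nu$ roots, and $V$ is $\mathfrak g$ or $\mathfrak g^*$. Call a vector *nilpotent* if the closure of its orbit contains $0$. A cocharacter defines a parabolic subgroup $P=LU$ and subspaces $V_P\supset V_P^+$, spanned by the weights $\ge0$ and $>0$ respectively.

Over an algebraic closure, every vector lies in $V_B$ for some Borel subgroup $B$. This is standard in characteristic zero, and it follows in general by lifting and by properness of the flag variety. A vector fixed by a maximal torus has a closed orbit. So a vector of $V_B$ is nilpotent exactly when it lies in $V_B^+$. Consequently, a vector of $V_P$ is nilpotent exactly when its image in $V_P/V_P^+$ is nilpotent for $L$.

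Let $\mathcal N$ and $\mathcal N^*$ be the sets of rational nilpotent vectors in $\mathfrak g$ and $\mathfrak g^*$. For a non-trivial character $\psi$ of $\mathbb F_q$, put $\hat f(\xi)=\sum_X\psi(\xi(X))f(X)$. The following fact goes back to Springer [S]. We give a proof that works in all characteristics.

**Lemma 5.1.** — *We have $\mathbf 1_{\mathcal N^*}\cdot\hat{\mathbf 1}_{\mathcal N}=q^{2\nu}\mathbf 1_0$.*

*Proof.* — Let $\theta_G$ be the difference of the two sides. It vanishes when $G$ is a torus. Let $\mathcal A$ be the span of the functions that are supported on $V_P$ and invariant under $V_P^+$, for some proper rational $P$. The Fourier transform and multiplication by the indicator of the nilpotent set respect these spaces.

Let $v\ne0$ be rational and nilpotent. The proper rational $P$ with $v\in V_P$ form a convex subcomplex of the spherical building. By Kempf [Ke], some rational cocharacter contracts $v$ to $0$. The subcomplex contains the direction of this cocharacter and no opposite direction, so it is contractible. For $v=0$ we get the whole building. Taking Euler characteristics gives
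$$\mathbf 1_{\mathcal N}\sum_P(-1)^{\operatorname{corank}P}\mathbf 1_{V_P}=\epsilon q^\nu\mathbf 1_0,\qquad\epsilon=\pm1.$$
Thus $\mathbf 1_{\mathcal N}\equiv\epsilon q^\nu\mathbf 1_0$ modulo $\mathcal A$, and the same holds for $\mathcal N^*$. Using both congruences, we find $\theta_G\in\mathcal A$.

On the other hand, for $\xi\in\mathfrak l^*$, the sum of $\theta_G$ over $\xi+V_P^+$ is $q^{2\dim U}\theta_L(\xi)$. For proper $P$ this vanishes by induction. So $\theta_G$ is also orthogonal to $\mathcal A$, and it is zero. ∎

**5.2.** Until the end of Section 6, $F$ has characteristic zero. We prove (W) for all data by induction on $|\Phi|$ and then on $d$. The case $\Phi=\emptyset$ is trivial. By §3.3 and Lemma 3.2, we may assume that (Z) holds and that $\Phi_\kappa$ is unramified.

Put $T^\natural=T_{\rm sc}\times Z$, and extend $\kappa$ trivially to $X_*(Z)$. Let $G_\Psi^\natural$ be the group attached to $(T^\natural,\Psi)$. It is isogenous to $G_\Psi$ and has the same Lie algebra over $F$. We apply the theory of endoscopy to these groups, but *the lattices $\mathfrak g_\Psi(\mathcal O)$ remain those of $G_\Psi$*.

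We use the following theorem of Waldspurger [W1], which is unconditional by [N]; see [KV, Theorem 4.1.3]. Over any $p$-adic field, suppose that $f$ on $\mathfrak g(F)$ and $f'$ on an endoscopic algebra $\mathfrak h(F)$ have matching orbital integrals. Then $\hat f$ matches $c\hat f'$. Here the Fourier transforms use compatible invariant forms, and the constant $c$ is a quotient of Weil indices. For the inverse transforms the constant is $c^{-1}$.

**Proposition 5.2.** — *Under the induction hypothesis, (W) holds for $d=0$.*

*Proof.* — Put $H=G_{\Phi_\kappa}$, $f=\mathbf 1_{\mathfrak g(\mathcal O)}$ and $f'=\mathbf 1_{\mathfrak h(\mathcal O)}$. We must show that $f$ and $f'$ match.

In either Lie algebra, let $\mathcal C$ be the open and closed set of elements on whose semisimple part all $\alpha\in\Phi$ have positive valuation. Apply Proposition 4.5 to every $G$-regular element of $\mathfrak h(F)$ outside $\mathcal C$. It shows that $(1-\mathbf 1_{\mathcal C})f$ matches $(1-\mathbf 1_{\mathcal C})f'$.

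In either dual space, let $\mathcal T$ be the open and closed set of elements whose semisimple part takes values of positive valuation on $X_*(T)$. Let $\mathcal F$ be the Fourier transform for a character that is trivial on $\varpi\mathcal O$ but not on $\mathcal O$. By Waldspurger's theorem, the operator $\mathcal R=\mathcal F^{-1}\mathbf 1_{\mathcal T}\mathcal F$ preserves matching.

Conjugating over $\bar{\mathcal O}$ into $V_B$ and using §5.1, we see two things. The integral points of $\mathcal T$ are those whose reduction lies in $\mathcal N^*$. The integral points of $\mathcal C$ are those whose reduction lies in the disjoint union of the sets $z+\mathcal N$, for $z\in\mathfrak z(\mathbb F_q)$.

Nilpotent linear forms vanish on $\mathfrak z$. Lemma 5.1 therefore gives
$$\mathcal Rf=f,\qquad\mathcal R(\mathbf 1_{\mathcal C}f)=q^{-r}f,\qquad r=\dim T-\dim Z>0.$$
The same formulas hold for $f'$, with the same $r$. So $(1-q^{-r})f$ matches $(1-q^{-r})f'$. ∎

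## 6. Invariance under central translations

**6.1.** We recall two results of Arthur, for a quasi-split group $G$ over a $p$-adic field. For a Levi subgroup $L$, let $\mathcal I_{ac}(L)$ and $S\mathcal I_{ac}(L)$ be his spaces of orbital and stable orbital integrals of functions of almost compact support. Such a function has compact support on each fibre of the Harish-Chandra map $H_L$, and each distribution below involves only one fibre. For a function $\varphi$ on the regular classes of $M(F)$, write $\varphi^{M'}(\delta)=\sum_x\Delta(\delta,x)\varphi(x)$.

The first result is the construction of the invariant distributions [A2, §2], with the normalization of [A3]. There are maps $\phi_L:C_c^\infty(G(F))\to\mathcal I_{ac}(L)$ and invariant distributions $I_M^L$ such that the weighted orbital integrals satisfy

$$J_M^G(\cdot,f)=\sum_{L\supset M}I_M^L(\cdot,\phi_L(f)).\tag{6.1}$$

Here $\phi_G(f)$ is the class of $f$, and $I_M^M(\cdot,\varphi)=\varphi$. For a tempered representation $\rho$ of $L(F)$, the traces of $\phi_L(f)$ on the fibres of $H_L$ are the Fourier coefficients of the weighted character
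$$\lambda\mapsto\operatorname{tr}\big(\mathcal M_L(\rho_\lambda,P)\,\mathcal I_P(\rho_\lambda,f)\big).$$
In this formula $\rho_\lambda$ is an unramified twist and $\mathcal I_P$ is parabolic induction. The operator $\mathcal M_L$ does not depend on $f$.

The second result is Local Theorem 1 of [A3, §6], proved in [A4]. There are *stable* distributions $S_M^G$, with $S_M^M(\cdot,\varphi)=\varphi$, such that for every elliptic endoscopic datum $M'$ of $M$,

$$I_M^G(\cdot,\varphi)^{M'}=\sum_{G'\in\mathcal E_{M'}(G)}\iota_{M'}(G,G')\,S_{M'}^{G'}(\cdot,\varphi^{G'})\tag{6.2}$$

on strongly $G$-regular elements. There is no condition on $p$. Arthur's Assumption 5.2 concerns only almost all places of number fields, and it is supplied by [N], [HD] and [W2].

As usual, functions on an endoscopic group attached to different auxiliary data are identified through the ratio of the transfer factors. The distributions $S$ respect these identifications [MW, II.1]. All our endoscopic data are unramified, and we fix an unramified $L$-embedding for each. We normalize the transfer factors to agree near $1$ with the factors $\langle\kappa,j\rangle$. By the proof of Lemma 4.1, this is compatible with Levi subgroups. The identifications are then multiplications by unramified characters.

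**6.2.** We return to the induction, with $d>0$. By Corollary 4.2 we may assume $d=\dim\mathfrak a$. Then (W) is equivalent to (1.1) for the proper Levi subgroup $M$ of $G^\natural$ in which $T^\natural$ is elliptic, and for the datum $M'$ defined by $\kappa$. We drop the sign $\natural$ from the reductive groups, and we keep the lattices of §5.2.

Let $H$ run over $G$ and the finitely many unramified groups obtained from it by iterated endoscopy. Each inherits a lattice $\mathfrak h(\mathcal O)$ from $X_*(T)$. For a large even integer $n$, the set $U_H=\exp(\varpi^n\mathfrak h(\mathcal O))$ is a normal subgroup of the hyperspecial subgroup $K_H$. Put
$$f_H=q^{n|\Phi_H|/2}\,\mathbf 1_{U_H}.$$

Let $L$ be a Levi subgroup of $H$ and $L'$ an unramified elliptic datum for $L$. Define $\tilde s_L^H$, $e_{L'}^H$, $\sigma_L^H$ and $\varepsilon_{L'}^H$ inductively by the conditions $e_L^H=\varepsilon_L^H=0$ and

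$$J_L^H(\cdot,f_H)^{L'}=e_{L'}^H+\sum_{H'\in\mathcal E_{L'}(H)}\iota_{L'}(H,H')\,\tilde s_{L'}^{H'},$$

$$\phi_L(f_H)^{L'}=\varepsilon_{L'}^H+\sum_{H'\in\mathcal E_{L'}(H)}\iota_{L'}(H,H')\,\sigma_{L'}^{H'}.$$

By the existence of transfer, the terms of the second line lie in $S\mathcal I_{ac}(L')$.

The terms of the first line vanish except at elements $\exp(\varpi^nY)$ with $Y$ integral. Multiplying $Y$ by $\varpi^n$ does not change the class of the Kostant point, as one sees by conjugating with $(2\rho^\vee)(\varpi^{n/2})\in G_{\rm sc}(F)$. It multiplies the discriminant factor by $q^{-n|\Phi_H|/2}$. So, for $n$ large, $e_{L'}^H(\exp\varpi^nY)$ is the difference between the two sides of (1.1) at $Y$. One value of $n$ works for all integral $Y$, since there are finitely many classes of maximal tori.

The induction hypothesis therefore gives

$$e_{L'}^H=0\quad\text{if }H\text{ has fewer roots than }G,\text{ or if }H=G\text{ and }L\supsetneq M.\tag{6.3}$$

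**Lemma 6.1.** — *For the pairs $(H,L)$ in (6.3), and for $(G,M)$, we have*
$$\text{(a)}\quad\tilde s_L^H=\sum_{R\supset L}S_L^R(\cdot,\sigma_R^H),\qquad\qquad\text{(b)}\quad e_{L'}^H=\varepsilon_{L'}^H\ \text{ for all }L'.$$

*Proof.* — We use induction on $\dim H$ and descending induction on $L$. The case $L=H$ is trivial. The inductive step is the same for every pair, so we write it for $(G,M)$, with $M'$ arbitrary. By (6.1) and (6.2),
$$J_M^G(\cdot,f_G)^{M'}=\sum_{L\supset M}\ \sum_{L'\in\mathcal E_{M'}(L)}\iota_{M'}(L,L')\,S_{M'}^{L'}(\cdot,\phi_L(f_G)^{L'}).$$
Substitute the defining expression for $\phi_L(f_G)^{L'}$. For $L\ne M$ we have $\varepsilon_{L'}^G=e_{L'}^G=0$, by induction and (6.3).

The triples $(L,L',G')$ with $G'\in\mathcal E_{L'}(G)$ correspond bijectively to the pairs formed by some $G'\in\mathcal E_{M'}(G)$ and a Levi subgroup $L'\supset M'$ of $G'$. One recovers $L$ as the centralizer of the split centre of $L'$. Moreover $\iota_{M'}(L,L')\,\iota_{L'}(G,G')=\iota_{M'}(G,G')$. Hence
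$$J_M^G(\cdot,f_G)^{M'}=\varepsilon_{M'}^G+\sum_{G'\in\mathcal E_{M'}(G)}\iota_{M'}(G,G')\sum_{L'\supset M'}S_{M'}^{L'}(\cdot,\sigma_{L'}^{G'}).$$

For $G'\neq G$, the inner sum is $\tilde s_{M'}^{G'}$ by induction. Taking $M'=M$ gives (a). Taking $M'\ne M$ gives (b). ∎

**Proposition 6.2.** — *For integral regular $\gamma$, the difference between the two sides of (W) is unchanged when $\gamma$ is replaced by a regular element of $\gamma+X_*(T)^\Gamma\otimes\mathcal O$.*

*Proof.* — Put $A=\exp(\varpi^nX_*(T)^\Gamma\otimes\mathcal O)$. This is a compact subgroup of the common split centre of $M$ and $M'$. It is contained in $U_G$, and in $U_H$ for every $H$ that occurs in the definition of $\varepsilon_{M'}^G$.

Suppose that $\mathcal I_P(\rho_\lambda,f_G)\ne0$. The induced representation then contains a $U_G$-fixed function $\varphi$ with $\varphi(k)\ne0$ for some $k\in K_G$. For $a\in A$,
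$$\rho(a)\varphi(k)=\varphi(k\cdot k^{-1}ak)=\varphi(k).$$
So the central character of $\rho$ is trivial on $A$.

It follows that $\phi_M(f_G)$ and its translates by $A$ have the same tempered traces on each fibre of $H_M$. By Kazhdan's density theorem [Ka], they have the same orbital integrals. The same argument applies to each $\phi_{M'}(f_H)$.

Transfer factors transform under central translations by a smooth character, which is trivial on $A$ for $n$ large. Unramified characters are also trivial on $A$. Hence $\varepsilon_{M'}^G$ is $A$-invariant. By Lemma 6.1, so is $e_{M'}^G$. ∎

**6.3. Proof of Theorem 3.1 in characteristic zero.** By Proposition 4.5 we may assume that $\gamma$ is integral and that $\Phi^\gamma=\Phi$.

Choose a parabolic $F$-subgroup with Levi factor $M$, and a base of $\Phi$ adapted to it. The sum of the fundamental coweights of the simple roots outside $M$ is $\Gamma$-invariant. By (Z) it lifts to some $\lambda\in X_*(T)^\Gamma$. Since $M\ne G$, there is a root $\alpha$ with $\langle\alpha,\lambda\rangle=1$.

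Choose $t\in\mathcal O^\times$ such that $\gamma'=\gamma+\lambda\otimes t$ is regular. Then $\alpha(\gamma')$ is a unit, so (W) holds at $\gamma'$ by Proposition 4.5. By Proposition 6.2 it holds at $\gamma$. ∎

## 7. Close fields

**7.1.** Now let $F=\mathbb F_q((\varpi))$. Let $\mathcal O_n$ be obtained from the Witt vectors of $\mathbb F_q$ by adjoining $\varpi_n=p^{1/n}$, and let $F_n$ be its fraction field. Then $\mathcal O_n/\varpi_n^n=\mathcal O/\varpi^n$. Fix a non-principal ultrafilter on the integers; "almost all $n$" refers to it.

In the ultraproduct of the $F_n$, let $\mathcal V$ be the ring of sequences whose valuations are bounded below. It is a localization of the ultraproduct of the $\mathcal O_n$, hence a henselian valuation ring. Its residue field is $F$. If $x=(x_n)$ has residue $\bar x$, then for each integer $m$,

$$\operatorname{val}\bar x\ge m\iff\operatorname{val}x_n\ge m\text{ for almost all }n.\tag{7.1}$$

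The extension $E/F$ lifts to a finite étale Galois extension $\mathcal V_E/\mathcal V$. For almost all $n$ this gives extensions $E_n/F_n$ with the same Galois group. The ring $\mathcal V_E$ is the valuation ring of bounded sequences in the $E_n$, and (7.1) holds in it with $m$ rational. The inertia groups and Frobenius classes agree, because they are detected on roots of unity of order prime to $p$.

Thus $T$ and its root datum lift to $\mathcal V$, and so does $\gamma$. We obtain data over $F_n$ with the same subsystems. For unramified $\Psi$, the group $G_\Psi$ is defined over the Witt vectors, and $\mathcal X=\mathcal X_\Psi$ is a smooth affine $\mathcal V$-scheme.

**Lemma 7.1.** — *For almost all $n$, the number $J_\pi(\Psi,\kappa)$ is the same over $F_n$ and over $F$.*

*Proof.* — Write $\Omega_n$ and $\Omega$ for the domains of integration, and $h_n$ and $h$ for the integrands.

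(a) *Every sequence $j_n\in\Omega_n$ defines a point of $\mathcal X(\mathcal V)$.* Write $x_n=u_nk_n$ as in §2.2. The map (2.1) is an isomorphism over $\mathcal V_E$, so $(u_n)\in N_0(\mathcal V_E)$. The coordinates of $j_n$ are therefore bounded.

(b) *Let $j\in\mathcal X(\mathcal V)$. For almost all $n$, we have $j_n\in\Omega_n$ if and only if $\bar j\in\Omega$, and $h_n(j_n)=h(\bar j)$.* The first assertion is (7.1).

For the polytopes, represent $j$ by $x\in G_\Psi(\mathcal V_E)$. Iwasawa decompositions of the $x_n$ have bounded factors. They reduce to an Iwasawa decomposition of $\bar x$, so the polytopes agree.

For the pairing, Lemma 2.1 and (2.2) give a class in $\operatorname{Br}(\mathcal V)=\operatorname{Br}(F)$. It is represented by a cyclic algebra built from an unramified extension of the Witt vectors and a power of $(\varpi_n)$. This algebra has the same invariant over $F_n$ as over $F$.

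(c) *Small balls have the same volume.* Embed $\mathcal X$ in an affine space over $\mathcal V$, and let $j\in\mathcal X(\mathcal V)$. Choose coordinates $t_i$ among the ambient ones so that the tangent space at $j$ is the graph of an integral linear map in the $t_i$.

By Hensel's lemma, for $m$ large the $t_i$ map the ball of radius $q^{-m}$ about $j_n$ in $\mathcal X(F_n)$ bijectively onto a polydisc of the same radius. The density of $dj$ is constant on this ball. The bound on $m$ depends only on the valuation of a Jacobian minor and on lower bounds for the valuations of finitely many coefficients. It is therefore independent of $n$, and it also works over $F$. By (7.1) the densities agree.

Now cover $\Omega$ by finitely many disjoint balls as in (c), contained in $\Omega$, on each of which $h$ is constant. Their centres lift to $\mathcal X(\mathcal V)$ by smoothness. For almost all $n$, the corresponding balls partition $\Omega_n$, and $h_n$ takes the same constant values on them. Otherwise a sequence of exceptional points would contradict (a) or (b). The lemma follows from (c). ∎

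**7.2.** There are finitely many subsystems. By (3.1), the numbers $S_\pi(\Psi)$ also agree for almost all $n$. So (W) over $F$ follows from (W) over $F_n$. This completes the proof of Theorems 3.1 and 1.1. ∎

## 8. Orbital integrals truncated by a divisor

**8.1.** The field $F$ is again arbitrary, and $\Phi$ is unramified. Let $\Phi_M=\Phi^{\xi_0}$, with $\xi_0$ invariant under $\Gamma$, and put $a=\mathbb R\Phi^\vee/\mathbb R\Phi_M^\vee$. Let $\Lambda$ be the lattice of $\Gamma$-invariants in the projection of $X_*(T)$ to $a$.

Let $\mathcal P$ be the set of parabolic subsets of $\Phi$ with Levi part $\Phi_M$. It indexes the chambers in $a^*$. A family $(Y_P)_{P\in\mathcal P}$ in $a$ is *orthogonal* if, for adjacent $P$ and $P'$, the difference $Y_P-Y_{P'}$ is a multiple of the image of a coroot of $P$ that separates them. It is *positive* if all these multiples are $\geq0$. Orthogonal families correspond to real toric divisors [CL1, §5].

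For $j\in\mathcal X_\Psi(F)$, let $H_P(j)$ be the image in $a$ of $H_{B\cap\Psi}(j)$, for any positive system $B\subset P$. Translate this family so that it vanishes at one fixed element of $\mathcal P^\Gamma$. Up to a translation by $\Lambda$, it is Arthur's family $(H_P(x))$, where $x\in G_\Psi(F)$ conjugates $j$ into a standard Levi subgroup with roots $\Psi\cap\Phi_M$. It is therefore $\Gamma$-equivariant, and $H_P(j)\in\Lambda$ for $P\in\mathcal P^\Gamma$.

Let $D$ be a $\Gamma$-equivariant orthogonal family. The weight of [CL1, §12] is
$$v_D(j)=\big|\{\lambda\in\Lambda:\ \xi(\lambda+H_P(j))\le\xi(D_P)\text{ for all }P\text{ and all }\xi\text{ in the chamber of }P\}\big|.$$
Put $J_D(\Psi,\kappa)=J(\Psi,\kappa,v_D)$. This is the integral written $J_D(G_\Psi,\kappa)$ in the introduction.

Let $Q\supset\Phi_M$ be a $\Gamma$-stable parabolic subset, defined by an invariant form $\xi_Q$. Choose $P\in\mathcal P^\Gamma$ inside $Q$. The simple coroots of $P$ outside $M$ give a basis of $\mathbb Z\Phi^\vee/\mathbb Z\Phi_M^\vee$ that is permuted by $\Gamma$. Let $\pi_Q:\mathbb Z\Phi^\vee\to\mathbb Z^{d_Q}$ add up the coordinates over each orbit lying in the Levi part of $Q$. Then $v_{\pi_Q}(\Pi(j)^{\xi_Q})$ is a constant multiple of Arthur's face volume $v_M^Q$.

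**Lemma 8.1.** — *There are constants $c_Q(D)$, independent of $\Psi$ and $j$, such that*
$$v_D(j)=\sum_Qc_Q(D)\,v_{\pi_Q}(\Pi(j)^{\xi_Q})$$
*whenever the family $D-H(j)$ is positive.*

*Proof.* — By positivity, the inequalities defining $v_D(j)$ cut out the convex hull of the points $D_P-H_P(j)$. This polytope is $\Gamma$-stable. Its intersection with $a^\Gamma$ is thus its projection to $a^\Gamma$, which is the hull of the points indexed by $\mathcal P^\Gamma$.

By Brion's formula [B], $v_D(j)$ is the value at $\xi=0$ of
$$\sum_{P\in\mathcal P^\Gamma}e^{-\xi(H_P(j))}\,b_P(\xi).$$
Here $b_P$ is the meromorphic continuation of $\sum e^{\xi(\lambda)}$, taken over $\lambda\in\Lambda\cap(D_P-C_P)$, and $C_P$ is the cone spanned by the simple relative coroots.

Let $\theta_P$ be Arthur's normalized product of these coroots. The function $\theta_Pb_P$ is holomorphic near $0$. Its restriction to a wall depends only on the images of the cone and of $\Lambda$ modulo the corresponding coroot. So the $\theta_Pb_P$ form a $(G,M)$-family near $0$, which depends only on $D$.

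Now apply the product formula $(cd)_M=\sum_Qc_M^Qd'_Q$ of [A1, Lemma 6.3], with $c_P=e^{-\xi(H_P(j))}$ and $d_P=\theta_Pb_P$. The value $c_M^Q(0)$ is $(-1)^{d_Q}$ times the face volume, and the lemma follows. ∎

**8.2. Proof of the identity in Theorem 1.2.** Let $\Phi_1,\dots,\Phi_n$ be the maximal sets among the $\Phi_{\kappa z}$, where $z$ runs over all characters of $\mathbb Z\Phi^\vee/\mathbb Z\Phi_M^\vee$. They are permuted by $\Gamma$. For a $\Gamma$-stable set $I$ of indices, put $\Phi_I=\bigcap_{i\in I}\Phi_i$, with $\Phi_\emptyset=\Phi$.

If $I\neq\emptyset$, then $\kappa$ is trivial on the coroots of $\Phi_I\cap\Phi_M$. The proof of Lemma 4.1 then shows that $\langle\kappa,j\rangle=1$ on $\mathcal X_{\Phi_I}(F)$. So we have to prove

$$\sum_I(-1)^{|I/\Gamma|}J_D(\Phi_I,\kappa)=0,\tag{8.1}$$

where the sum includes the empty set.

We may assume that $\gamma$ is integral. By Lemma 2.2, the family $D_\gamma-H(j)$ is positive for every $j\in\Omega_{\Phi_I}$. Since $D-D_\gamma$ is positive, so is $D-H(j)$. Lemma 8.1, Lemma 4.1 and Theorem 3.1 now give
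$$J_D(\Phi_I,\kappa)=\sum_Qc_Q(D)\sum_{z\in(\mathbb C^\times)^{d_Q}}S_{\pi_Q}\big(\Phi_I\cap\Phi^{\xi_Q}\cap\Phi_{\kappa z}\big).$$

Fix $Q$ and $z$. The system $\Phi_{\kappa z}$ is contained in some $\Phi_i$. Being $\Gamma$-stable, it is contained in $\Phi_{i'}$ for every $i'$ in the orbit of $i$. Adding this orbit to $I$, or removing it, leaves the term indexed by $(Q,z)$ unchanged and reverses the sign $(-1)^{|I/\Gamma|}$. This proves (8.1). ∎

The same argument proves (8.1) for any weight that is a linear combination of face volumes.

**8.3.** Suppose that $T$ is a maximal torus of $G$ over $\mathcal O$, as in [CL1], and let $j$ be the inclusion. Then
$$\langle\kappa,j\rangle=\prod_\alpha(-1)^{\operatorname{val}\alpha(\gamma)}=\Delta_\kappa(\gamma),$$
where $\alpha$ runs over the symmetric orbits outside $\Phi_\kappa$. In characteristic zero this is the usual value of the transfer factor, computed with unit $a$-data. It passes to characteristic $p$ by step (b) of Lemma 7.1.

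Divide (8.1) by $|\gamma|_\Phi$. In the notation of [CL1], we obtain
$$\Delta_\kappa(\gamma)\,J_D^{G,\kappa}(\gamma)=\sum_{I\ne\emptyset}(-1)^{|I/\Gamma|-1}q^{d_I(\gamma)}J_D^{G_I,\kappa}(\gamma).$$
For split $G$, the group $\Gamma$ fixes every index, and this is the formula of [CL1, §1.2]. In general our sign differs from the one printed in [CL1, §12] by the signature of Frobenius on $I$.

**8.4. Optimality.** Take $G=\mathrm{SL}_4$, with $T$ diagonal and $M$ of type $(2,1,1)$. Choose $\kappa$ with $\kappa(\alpha_{12}^\vee)\neq1$, and $\gamma$ with all root valuations equal to a fixed $m\ge1$. All the pairings $\langle\kappa,j\rangle$ equal $1$, and $\Lambda$ is a root lattice of type $A_2$.

Let $D^0_\gamma$ be a translate of $D_\gamma$ with vertices in $\Lambda$. Let $R_P$ be the sum of the two simple coroots of $P$, and put $D=D_\gamma^0-R$. All six edges of $D-D_\gamma$ have length $-1$.

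The weight $v_D(j)$ counts the interior lattice points of the polygon with vertices $N(j)=D^0_\gamma-H(j)$. Using lattice area and lattice length, put
$$w(j)=\operatorname{area}N(j)-\tfrac12\operatorname{perimeter}N(j)+1.$$
This is a linear combination of face volumes of $H(j)$, so (8.1) holds for $w$. By Pick's formula, $v_D(j)=w(j)$ whenever $N(j)$ has dimension two.

No $\Phi_i$ contains $\alpha_{12}$. Each $\Phi_i$ therefore misses one of $\alpha_{13},\alpha_{23}$ and one of $\alpha_{14},\alpha_{24}$. By Lemma 2.2, $N(j)$ has dimension two for every $j\in\Omega_{\Phi_I}$ with $I\ne\emptyset$. The left side of (8.1) is thus
$$\int_{\Omega_\Phi}(v_D-w)\,dj,$$
and the integrand is bounded independently of $q$.

By the Iwasawa decomposition, this integral is a positive multiple of an average over $X=j(\gamma)\in\gamma+\mathfrak n_0(\mathcal O)$. For a proportion $(1-q^{-1})^3$ of these $X$, the three superdiagonal entries are units. Then $\mathcal O^4$ is a cyclic $\mathcal O[X]$-module, so $j$ is represented in $\mathrm{GL}_4(F)$ by the Vandermonde matrix of $\gamma$. Its minors show that $H(j)$ is a translate of $D_\gamma$.

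For these $X$ the polygon $N(j)$ is a point, and $v_D(j)-w(j)=-1$. So the integral is negative for large $q$, and (8.1) fails. This completes the proof of Theorem 1.2. ∎
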